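\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\sym}{{\rm sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\quad\itshape}{\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}\ }

\title{Modularity of solvable Artin representations over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{\bf Introduction}

Fix a number field $F$ and an Artin representation $\rho:\Gal(\overline F/F)\to\GL(n,\C)$. One calls $\rho$ {\it modular} if $L(s,\rho)=L(s,\pi_f)$ for an isobaric automorphic representation $\pi=\pi_\infty\otimes\pi_f$ of $\GL(n,\A_F)$. The {\it strong Artin conjecture} of Langlands predicts that this is always so. Ramakrishnan ([Ra]) proved it when the image of $\rho$ is solvable and lies in ${\rm GO}(4,\C)$. Our purpose is to dispense with both the orthogonal structure and the bound on the dimension, over a class of fields which includes $\Q$.

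A finite extension of number fields, normal or not, will be called {\it solvable} if its Galois closure has solvable group.

\begin{stmt}{Theorem A}
Let $F$ be a totally real number field, or any solvable extension of one. Then every Artin representation $\rho$ of $F$ with solvable image is modular. The associated representation $\pi$ is cuspidal iff $\rho$ is irreducible.
\end{stmt}

There is no condition on the dimension, the ramification, or the complex conjugations. The fields allowed include all CM fields and all fields of degree at most $4$.

\begin{stmt}{Corollary B}
Let $F$ be as in Theorem A. Then arbitrary tensor products of solvable Artin representations of $F$ are modular. The strong Dedekind conjecture holds for every solvable extension $N/F$: the ratio $\zeta_N(s)/\zeta_F(s)$ is the $L$-function of an isobaric representation of $\GL([N:F]-1,\A_F)$.
\end{stmt}

One would like Theorem A for every number field, and we do not obtain this. Our method needs discrete series at all the archimedean places of the bottom field. A quintic field with group $S_5$ and a complex place, for instance, is not covered, and over such a field the theorem of [Ra] is not superseded.

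\medskip

Let us recall the earlier work. The solvable case in dimension $2$ is due to Langlands and Tunnell ([La], [Tu]), and the nilpotent case in any dimension to Arthur and Clozel ([AC]). Representations induced from characters of cubic extensions were treated in [JPSS1]. After [Ra], Martin ([Ma1], [Ma2]) settled two more families in dimension $4$. Recently Gan ([Ga]) constructed the adjoint lifting from $\GL(3)$ under a local hypothesis, and Wang ([Wan]) completed the solvable case in dimension $3$, along with the primitive solvable case in dimension $6$. For primitive solvable representations of dimension $5$, Liu obtains a match at almost all places under a hypothesis on real zeros, a result found independently by Goel; see [Li2], Theorem 19.1. The main subject of [Li2] is a proof of Artin's {\it holomorphy} conjecture over every number field, and other preprints of 2026 on that conjecture are cited there. We make no use of them. Beyond dimension $3$, holomorphy is not known to imply modularity.

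\medskip

The difficulty in the solvable case is that cyclic descent determines the Satake parameters at inert places only up to roots of unity. To remove this ambiguity one needs functoriality along non-normal extensions. Theorem A is deduced from the following result.

\begin{stmt}{Theorem C}
Let $F$ be totally real, $L/F$ a solvable extension, and $\sigma$ a unitary cuspidal representation of $\GL(r,\A_L)$. There is an isobaric sum $I_L^F(\sigma)$ of unitary cuspidal representations, on $\GL(r[L:F],\A_F)$, whose parameter at $v$ is $\oplus_{w|v}\Ind_{L_w}^{F_v}(\sigma_w)$ for almost all $v$. This holds at every $v$ above an odd prime over which $L/\Q$ and $\sigma$ are unramified.
\end{stmt}

We prove Theorem C by a converse theorem. The twists that we can control are supplied by the next statement, in which $t(\cdot)$ denotes the Satake parameter and $f(w/v)$ the residue degree.

\begin{stmt}{Theorem D}
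Let $F$ be totally real and $E/F$ a solvable Galois extension of degree $m$. Let $\tau$ be a regular algebraic, self-dual, cuspidal representation of $\GL(N,\A_F)$ with trivial central character, which is supercuspidal at some finite place. Assume that $N>1$ is prime to $2m$. Then for every intermediate field $L$ there is a cuspidal representation $\tau_L$ of $\GL(N,\A_L)$ such that
$$t(\tau_{L,w})=t(\tau_v)^{f(w/v)}$$
whenever $w$ lies above a finite place $v$ unramified for $\tau$ and $E$.
\end{stmt}

The field $L$ may have any signature, so no Galois representations are available over $L$. The proof, in section 3, shows that the unknown roots of unity are constant in a Taylor--Wiles family. They are therefore invariant under the monodromy of the Frobenius eigenvalues in that family, and this forces them to be trivial. Patching was used to propagate functoriality by Newton and Thorne ([NT]). The perfect complexes that we use over $L$ come from Calegari--Geraghty ([CG]) and Khare--Thorne ([KT]), and the device of tensoring with an induced character is due to Harris ([Ha]).

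These $\tau$ are far too few for the converse theorems of Cogdell and Piatetski-Shapiro ([CPS]). In sections 5 and 6 we prove one (Theorem 5.2) which asks only for twists by generic cusp forms on $\Sp(2n)$ with a {\it fixed} discrete series at infinity. As in [CPS], one forms sums of Whittaker functions over a mirabolic subgroup. We show that these sums vary continuously with the mirabolic subgroup. The idea of extracting automorphy from an average of functional equations goes back to Venkatesh ([Ve]); see also [BFL].

\section{\bf Preliminaries on solvable base change}

Cuspidal representations are taken to be unitary, and an isobaric representation is a sum of their twists by real powers of $|\det|$. Local components are identified with their parameters ([HT], [He]). Cyclic base change $\pi\mapsto\pi_E$ and cyclic automorphic induction ([AC]) are then restriction and induction at every place. Satake parameters are regarded as multisets. The following facts will be used freely.

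\begin{enumerate}
\item[(1.1)] An isobaric representation is determined by almost all of its components. For cuspidal $\pi,\pi'$, the partial $L$-function $L^T(s,\pi\times\overline{\pi'})$ has no zero in $\Re(s)\ge1$. It has a pole at $s=1$ iff $\pi\simeq\pi'$, and that pole is simple ([JS], [Sh]). The complete $L$-function has a functional equation; if the ranks differ, it is entire and bounded in vertical strips ([JPSS2], [GS]).
\item[(1.2)] Given a $p$-adic parameter $\phi$, for all sufficiently ramified characters $\mu$ the factor $\gamma(s,\phi\otimes\mu,\psi)$ is a monomial $ab^s$ which depends on $\phi$ only through its dimension and determinant ([De]).
\item[(1.3)] If a cuspidal representation and an Artin representation have the same $L$-factors at almost all places, they have the same $L$-factors everywhere. This is the comparison of functional equations in section 4 of [Ra].
\end{enumerate}

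We also use the Grunwald--Wang theorem, and the existence of solvable extensions with prescribed completions which are linearly disjoint from a given field ([CHT], section 4.1).

\begin{stmt}{Lemma 1.4}
Let $E/k$ be a solvable Galois extension of degree prime to $n$. Base change is a bijection from the cuspidal representations of $\GL(n,\A_k)$ with central character $\omega$ onto the $\Gal(E/k)$-invariant cuspidal representations of $\GL(n,\A_E)$ with central character $\omega\circ N_{E/k}$.
\end{stmt}

{\it Proof}. Suppose that the degree is a prime $\ell$, and let $\delta$ be a character defining $E/k$. By [AC], Chapter 3, Theorem 4.2, base change preserves cuspidality, and an invariant cuspidal representation has exactly $\ell$ descents $\pi\otimes\delta^i$. Since $\ell\nmid n$, exactly one of them has central character $\omega$. In general, descend by induction to a cyclic subextension of prime degree. The descent is invariant, by uniqueness, and so it descends to $k$. \qed

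\medskip

For $\pi$ cuspidal over $k$ and $k\subset L\subset E$, we write $\pi[L]$ for the descent of $\pi_E$ to $L$ with central character $\omega_\pi\circ N_{L/k}$. (See [Raj] for solvable descent in general.) It is the only isobaric representation over $L$ with this central character and this base change. If $v$ is unramified for $\pi$ and $E$, and $e$ is the residue degree of $E/L$ at $w|v$, then $\pi[L]_w$ is unramified and
$$t(\pi[L]_w)^e=t(\pi_v)^{ef(w/v)}.\leqno(1.5)$$
If $k'/k$ is a solvable Galois extension disjoint from $E$, and $\pi_{k'}$ is cuspidal, uniqueness gives
$$\pi_{k'}[Lk']\simeq(\pi[L])_{Lk'}.\leqno(1.6)$$

\section{\bf Modularity modulo Theorem C}

We admit Theorem C and prove Theorem A. It suffices to match an irreducible $\rho$ with a cuspidal representation at almost all places.

First let $F$ be totally real. We argue as in [AC], Chapter 3, section 7. By Brauer's theorem, $\rho$ is an integral combination of representations induced from characters of solvable extensions. Theorem C gives distinct cuspidal $\pi_j$ and integers $m_j$ such that, outside a finite set $T$, the eigenvalues of $\rho({\rm Frob}_v)$ form the virtual multiset $\sum_jm_j\,t(\pi_{j,v})$. Hence
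$$L^T(s,\rho\otimes\overline\rho)=\prod_{i,j}L^T(s,\pi_i\times\overline\pi_j)^{m_im_j}.$$
Comparing poles at $s=1$ gives $\sum m_j^2=1$. As $\rho$ has positive dimension, it matches one of the $\pi_j$.

Now let $F_0\subset F\subset E$, with $F_0$ totally real, $E/F_0$ solvable and Galois, and $\rho$ a representation of $\Gal(E/F)$. We use induction on $[E:F]$. Choose a cyclic subextension $K/F$ of prime degree $\ell$, with character $\delta$. If $\rho_K$ is reducible, then $\rho$ is induced from $K$ and we apply [AC]. Otherwise the cuspidal representation attached to $\rho_K$ descends to a cuspidal $\sigma$ over $F$. Its Satake parameters are roots of unity of bounded order.

Suppose that $\sigma$ matches none of the $\rho\otimes\delta^j$. For each $j$ modulo $\ell$, pick a place $w_j$ where they differ, above an odd prime $p_j$ over which $E/\Q$ and $\sigma$ are unramified. Pick also a place $v_0$ of $F_0$, prime to the $p_j$, which splits completely in $E$. Let $\eta$ be a character of $F$ of finite order with the following properties:
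\begin{enumerate}
\item[(i)] it is ramified at exactly one place above $v_0$;
\item[(ii)] it is unramified at all the places $w$ above the $p_j$, and the orders of the $\eta(\varpi_w)$ there are distinct large primes.
\end{enumerate}
By (i), inertia at $v_0$ singles out one block of $\Ind_F^{F_0}(\rho\otimes\delta^j\eta)$, so this representation is irreducible. By the first case it matches a cuspidal $R_j$. Moreover
$$\boxplus_j\,I_F^{F_0}(\sigma\otimes\delta^j\eta)\simeq\boxplus_j\,R_j,$$
since at almost all places both sides are induced from $\rho_K\otimes\eta_K$. Counting ranks, we find that $I_F^{F_0}(\sigma\otimes\eta)\simeq R_j$ for some $j$.

Consider the place of $F_0$ below $w_j$. By (ii), the order of an eigenvalue of the induced parameter shows which place of $F$ it comes from. So $\sigma$ and $\rho\otimes\delta^j$ agree at $w_j$, a contradiction. Thus a twist of $\sigma$ matches $\rho$. \qed

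\section{\bf Proof of Theorem D}

We will show that $\tau_L=\tau[L]$ has the required property. The main step takes place over a CM field.

Let $M$ be an imaginary CM field with maximal totally real subfield $M^+$. Let $M\subset L\subset E$, where $E/M^+$ is solvable and Galois and $[E:M]=m$. Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL(n,\A_M)$, with $n$ prime to $2m$. Fix a prime $p\ge2n+2$, not dividing $m$, such that $\zeta_p\notin M$ and both $\pi$ and $E/M$ are unramified above $p$. Fix $\overline\Q_p\simeq\C$, and let $r(\pi)$ be the Galois representation of $\pi$, with reduction $\overline r$. In the next proposition and its proof, Satake parameters are multiplied by $q^{(n-1)/2}$, so that over $M$ they are the eigenvalues of Frobenius.

\begin{stmt}{Proposition 3.1}
Assume that $\overline r$ is irreducible over $E(\zeta_p)$. Let $v\nmid p$ be a place of $M$, split over $M^+$ and unramified for $\pi$ and $E$. Let $w$ be a place of $L$ of degree one above it, and write $t(\pi_v)=\{a_1,\dots,a_n\}$. Then there are $m$-th roots of unity $z_1,\dots,z_n$ such that
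$$t(\pi[L]_w)=\{z_1a_{\sigma(1)},\dots,z_na_{\sigma(n)}\}$$
for every permutation $\sigma$ with $a_{\sigma(i)}\equiv a_i$ modulo the maximal ideal of $\overline\Z_p$ for all $i$.
\end{stmt}

{\it Proof}. We may replace $M^+$ by a solvable totally real extension in which the place below $v$ splits completely, and which is disjoint from the field cut out by $\overline r$ over $E(\zeta_p)$. This is harmless by (1.6). We may thus place ourselves in the setting of [Th1], section 6: the extension $M/M^+$ is unramified at finite places, $4$ divides $[M^+:\Q]$, and the places above $p$ and the ramified places of $\pi$ are split.

Then $\pi$ comes from a definite unitary group ([Lab]). Fix a sufficiently small level for it, hyperspecial outside a finite set of split places prime to $pv$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $\F$.

\step{Step 1: A Hecke operator over $L$.}
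Call a cuspidal $\pi'$ a {\it neighbour} of $\pi$ if it comes from the same unitary group in the same weight, at a level which has been shrunk only at a finite set $Q$ of further split places prime to $pv$.

Away from $Q$, the parameters of $\pi'$, and hence those of $\pi'[L]$, are trivial on fixed open subgroups of inertia. So there is a neat level $U\subset\GL(n,\A_{L,f})$, maximal at $p$ and at $w$, for which every $\pi'[L]$ has fixed vectors away from $Q$. The $\pi'[L]$ are regular algebraic of one and the same weight, as $L$ is totally complex. They therefore occur in the cohomology of a fixed local system $V$ of free $\cO$-modules on the locally symmetric spaces $X_{U'}$ of $\GL(n)/L$ ([Cl]).

By Franke ([Fr]), each of the finitely many eigensystems in $H^*(X_U,V)[1/p]$ belongs to an isobaric representation. Unless it is $\pi[L]$, it differs from $\pi[L]$ in its central character or in its base change to $E$. So at some good place it is distinguished from $\pi[L]$ by the determinant of the Satake parameter $t$, or by a symmetric function of $t^e$, with $e$ as in (1.5). Taking a product, we get an integral Hecke operator $h$ which vanishes on all these eigensystems except that of $\pi[L]$, and does not vanish on that one. By (1.5), its eigenvalue $h(\pi')$ on $\pi'[L]$ is a fixed polynomial in the Frobenius data of $r(\pi')$ at finitely many places. The sets $Q$ will avoid these places and the bad places of $U$.

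Only finitely many multisets have $m$-th power $\{a_i^m\}$. Choose a symmetric polynomial $\lambda$ over $\cO$ which vanishes at $t(\pi[L]_w)$ and at none of the others, and view it as a Hecke operator at $w$. Then $h\lambda$ is nilpotent on $H^*(X_U,V)[1/p]$. So for suitable $a,b\ge1$ the operator
$$x=p^a(h\lambda)^b$$
kills $H^*(X_U,V)$. Replacing $x$ by a power, we may assume that it is zero on $R\Gamma(X_U,V)$ in the derived category.

\step{Step 2: Taylor--Wiles places.}
We recall the construction in sections 4 to 6 of [Th1]; see also [Th2], section 7. It applies because an irreducible subgroup of $\GL(n,\F)$ is adequate when $p\ge2n+2$.

For each $k\ge1$ it gives a set $Q_k$ of split places of $M^+$ of norm $\equiv1\pmod{p^k}$, with $|Q_k|$ independent of $k$. For each of them one chooses a place of $M$ above it and an eigenvalue $\overline\alpha$ of $\overline r({\rm Frob})$. Let $\Delta_k$ be the product of the $p$-parts of the multiplicative groups of the residue fields. One obtains a module $H_k$ of automorphic forms, free over $\cO[\Delta_k]$, whose coinvariants are the module $H_0$ at the original level, localized at $\overline r$. The eigenforms in $H_k$ give neighbours $\pi'$. At the chosen places, $r(\pi')$ is a direct sum of two blocks. The first is unramified and lifts the eigenvalues other than $\overline\alpha$. The second lifts the $\overline\alpha$-eigenspace, and inertia acts on it by scalars, through the character by which $\Delta_k$ acts on the eigenform.

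We need in addition that {\it the places in $Q_k$ split completely in $E$}. In the proof of [Th1], Proposition 4.4, the places are found by the Tchebotarev theorem. For a non-zero dual Selmer class $\kappa$, one needs an element $g$ fixing $\zeta_{p^k}$ such that $\kappa(g)$ has non-zero trace on an eigenspace of $\overline r(g)$. It is shown there that $\kappa$ is non-zero over the field $M_k$ cut out by ${\rm ad}\,\overline r$ and $\zeta_{p^k}$. It remains non-zero over $EM_k$, because $p\nmid m$. Also $\overline r$ is irreducible, hence adequate, over $E(\zeta_{p^k})$, because $p\nmid n$. So the same argument produces $g$ in the Galois group of $E(\zeta_{p^k})$, as required.

\step{Step 3: An integral equation.}
We claim that there are monic polynomials $P_k\in\cO[\Delta_k][X]$, of a degree $\varrho$ independent of $k$ and congruent to $X^\varrho$ modulo the augmentation ideal, with the following property. For each eigenform in $H_k$, with neighbour $\pi'$ and character $\varphi$ of $\Delta_k$,
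$$\varphi(P_k)\big(x(\pi'[L])\big)=0.\leqno(3.2)$$

Let $y$ be a place of $L$ above $Q_k$. By Step 2, $\pi'[L]_y$ is just the component of $\pi'$ below $y$. Let $d$ be the multiplicity of the chosen residual eigenvalue; at the conjugate places of $M$ we use the dual eigenvalue. Let $U_0\subset U$ be parahoric of type $(n-d,d)$ at each such $y$. Let $U_1\subset U_0$ be the kernel of the map to a $p$-group $\Delta'$ given by the determinants of the second blocks.

The complex $R\Gamma(X_{U_1},V)$ is perfect over $\cO[\Delta']$, and its derived coinvariants are $R\Gamma(X_{U_0},V)$, compatibly with Hecke operators (see [KT], or [ACC], sections 2 and 6.5). At both levels, the double cosets of ${\rm diag}(\varpi_y1_j,1_{n-j})$, $1\le j\le n$, commute with each other and with $\Delta'$. Their eigenvalues record the characteristic polynomials of the two blocks. Let $\varepsilon$ be the idempotent which cuts out the residual eigenvalues for which the second block is $\overline\alpha,\dots,\overline\alpha$ and the first consists of the remaining eigenvalues of $\overline r({\rm Frob})$.

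The trace map identifies $\varepsilon R\Gamma(X_{U_0},V)$ with the summand of $R\Gamma(X_U,V)$ on which the spherical operators at the $y$ have the residual eigenvalues of $\overline r$. It suffices to check this over $\F$, one place at a time. Let $\mathcal M$ be the cohomology of $V\otimes\F$ at Iwahori level. Since $q_y\equiv1\pmod p$ and $p>n$, the Iwahori--Hecke algebra acts through the group algebra of $\Z^n\rtimes S_n$. The cohomology at levels $U$ and $U_0$ consists of the invariants of $S_n$ and of $S_{n-d}\times S_d$, and our operators are orbit sums in $\Z^n$. Order the residual eigenvalues so that $\overline\alpha$ comes last, and let $\mathcal M'$ be the corresponding generalized eigenspace of $\Z^n$. Its stabilizer in $S_n$ lies in $S_{n-d}\times S_d$. Projection to $\mathcal M'$ therefore identifies both sides with the invariants of this stabilizer in $\mathcal M'$, compatibly with the trace.

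Represent $\varepsilon R\Gamma(X_{U_1},V)$ by a minimal complex $C^\bullet$ of free $\cO[\Delta']$-modules. By the last paragraph its total rank is at most $\varrho=\dim H^*(X_U,V\otimes\F)$, and $x$ is null-homotopic on its coinvariants. Lifting the homotopy, we represent $x$ by a chain map which vanishes modulo the augmentation ideal. Let $P'$ be its characteristic polynomial on $\oplus_iC^i$, multiplied by a power of $X$ so as to have degree $\varrho$. Then $P'(x)$ kills the cohomology of $C^\bullet$.

By Step 2, $\pi'[L]_y$ is an irreducible principal series, induced from an unramified representation of $\GL(n-d)$ and a twist of an unramified representation of $\GL(d)$. Its Jacquet module shows that it has a $U_1$-fixed vector in the image of $\varepsilon$, on which $\Delta'$ acts by the pull-back of $\varphi$ under a fixed homomorphism $\Delta'\to\Delta_k$. The image $P_k$ of $P'$ under this homomorphism satisfies (3.2).

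\step{Step 4: Patching.}
Include $v$ among the framed places, with the unramified deformation condition. Patching, as in the proof of [Th1], Theorem 6.8, gives an equidimensional complete local ring $R_\infty$, a homomorphism $S_\infty\to R_\infty$ from a power series ring over $\cO$ of the same dimension, and an $R_\infty$-module $H_\infty$. This module is finite free over $S_\infty$, and reduces to $H_0$ modulo the augmentation ideal of $S_\infty$. Its support is thus a union of irreducible components, and contains the point $\xi:R_\infty\to\cO$ defined by $\pi$. Moreover
$$R_\infty=R'[[X_{ij}]],$$
where the $n^2$ variables $X_{ij}$ parametrize the lifts of $\overline r({\rm Frob}_v)$.

Lift $P_k$ to $S_\infty[X]$, and lift the element $h$ of the $k$-th deformation ring to $R_\infty$. Passing to a subsequence, we may assume that these converge to $P$ and $h_\infty$. Then $\xi(P)=X^\varrho$ and $\xi(h_\infty)=h(\pi)\neq0$. Let $A=(A_1,\dots,A_n)$ denote the eigenvalues of the universal lift at $v$, and consider
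$$\prod_{z\in\mu_m^n}P\big(p^a\,h_\infty^b\,\lambda(z_1A_1,\dots,z_nA_n)^b\big).\leqno(3.3)$$
This is symmetric in $A$, so it lies in $R_\infty$. By (1.5) and (3.2), the corresponding element at level $k$ vanishes on every eigenform, and so kills $H_k$. Hence (3.3) kills $H_\infty$.

The minimal primes of $R_\infty$ are extended from $R'$. Therefore (3.3) becomes zero in $B=\cO[[X_{ij}]]$ when we specialize $R'$ by $\xi$. Let $\widetilde B$ be the local $B$-algebra obtained by adjoining ordered roots $A_i\equiv a_i$ of the characteristic polynomial.

The ring $\widetilde B$ is a domain. Indeed, it is a completed local ring of the scheme of matrices with ordered eigenvalues. That scheme is finite flat over affine space, hence Cohen--Macaulay. It is smooth over $\cO$ where the matrix has a cyclic vector, and the complement of this locus has codimension at least $2$. So it is normal, and so are its completions.

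Consequently a single factor of (3.3), indexed by $z$ say, vanishes in $\widetilde B$. Each permutation $\sigma$ as in the statement gives a point of $\widetilde B$ above $\xi$, with $A_i=a_{\sigma(i)}$. Evaluating there gives $\lambda(z_1a_{\sigma(1)},\dots,z_na_{\sigma(n)})=0$. The proposition follows from the choice of $\lambda$. \qed

\medskip

{\it Proof of Theorem D}. Fix $w|v$, and let $u$ be a place where $\tau$ is supercuspidal. Make a solvable totally real base change, disjoint from $E$ and split at $u$, whose completions above $v$ are unramified of degree $f(w/v)$. By (1.6) we may then assume that $f(w/v)=1$. Write $t(\tau_v)=\{\alpha_1,\dots,\alpha_N\}$ and $t'=t(\tau[L]_w)$.

Choose a CM quadratic extension $M/F$, disjoint from $E$, in which $u$ and $v$ split, and fix places $\tilde u,\tilde v$ above them. Choose a cyclic extension $F_1/F$ of prime degree $\ell>\max(N,m)$ in which $v$ splits and $u$ is inert, and put $M_1=MF_1$. Let $\nu$ be an algebraic Hecke character of $M_1$ with $\nu\nu^c=1$, unramified above $v$, and put
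$$\pi=I_{M_1}^M(\tau_{M_1}\otimes\nu),\qquad n=N\ell.$$
We take the infinity type of $\nu$ so widely spaced that $\pi$ is regular algebraic. At $\tilde u$ we require the quotients of $\nu$ by its conjugates to have order greater than $N$, so that $\pi_{\tilde u}$ is supercuspidal. Let $\beta_1,\dots,\beta_\ell$ be the values of $\nu$ at uniformizers above $\tilde v$.

The representation $I_{LM_1}^{LM}(\tau[L]_{LM_1}\otimes\nu_{LM_1})$ has the central character and the base change to $EM$ which characterize $\pi[LM]$. So the Satake parameters of $\pi$ at $\tilde v$, and of $\pi[LM]$ at the place above $w$ and $\tilde v$, are
$$\{\alpha_i\beta_k\}_{i,k}\quad{\rm and}\quad\textstyle\coprod_k\beta_k\,t'.$$

Now choose a large prime $p\equiv2\pmod n$. The parameter $\pi_{\tilde u}$ is a twist of an irreducible representation of a finite group, so $\overline r$ is irreducible. It stays irreducible over $EM(\zeta_p)$, whose degree over $M$ is prime to $n$.

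We are still free to multiply $\nu$ by $\mu/\mu^c$, with $\mu$ of finite order, trivial above $u$ and $p$, and unramified above $v$. This multiplies the $\beta_k$ by arbitrary roots of unity. Using roots of unity of order prime to $p$ for (i), and then of $p$-power order for (ii), we arrange that
\begin{enumerate}
\item[(i)] $\alpha_k\beta_k\equiv1$ modulo the maximal ideal of $\overline\Z_p$, for $1\le k\le N$;
\item[(ii)] $\alpha_i\beta_k/\alpha_j\beta_l\notin\mu_m$ for all $i,j$, whenever $k\ne l$.
\end{enumerate}

Apply Proposition 3.1. If two eigenvalues $a_i,a_j$ are congruent but distinct, their transposition gives $\{z_ia_i,z_ja_j\}=\{z_ia_j,z_ja_i\}$, and so $z_i=z_j$. The residue class containing the $\alpha_k\beta_k$ has at least two distinct members, so $z_i$ takes a constant value $\zeta$ on it. By (ii), each $\zeta\alpha_k$ then occurs in $t'$ at least as often as $\alpha_k$ occurs in $t(\tau_v)$. Thus $t'=\zeta\,t(\tau_v)$. Both parameters have determinant $1$, so $\zeta^N=\zeta^m=1$, and $\zeta=1$. \qed

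\section{\bf Twisted $L$-functions at the ramified places}

Keep the notation of Theorem D. For an isobaric representation $\sigma$ over $L$ and a place $v$ of $F$, put
$$\fd_v(L,\sigma)=\prod_{w|v}\frac{\gamma(s,\tau_{L,w}\otimes\sigma_w,\psi_w)}{\gamma(s,\tau_v|_{L_w}\otimes\sigma_w,\psi_w)},$$
where the additive character is composed with the trace from $L$ to $F$.

By Theorem D, this is $1$ if $v$ is unramified for $\tau$ and $E$. It is also $1$ if $v$ splits completely in $E$. It is $1$ at the archimedean places too, since a regular self-dual parameter of $W_\R$ of odd dimension is determined by its determinant and its restriction to $\C^*$. The next lemma deals with the places where only $\tau$ is ramified.

\begin{stmt}{Lemma 4.1}
If $v$ is a finite place unramified in $E$, and $\sigma$ is unramified above $v$, then $\fd_v(L,\sigma)=1$.
\end{stmt}

{\it Proof}. Suppose that $\sum n_i\Ind_{L_i}^F\rho_i=0$, where $L_i\subset E$ and each $\rho_i$ is a sum of Artin representations induced from characters through towers of cyclic extensions. The $\rho_i$ are automorphic by [AC]. We claim that
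$$\prod_i\fd_v(L_i,\rho_i)^{n_i}=1.\leqno(4.2)$$
Twist all the $\rho_i$ by a character of $F$ of finite order, trivial at $v$ and highly ramified at the other finite places where $\tau$ or $E$ ramifies. By (1.2), $\fd_{v'}(L_i,\rho_i)$ is then $1$ for all $v'\neq v$. For a large finite set $T$, Theorem D gives $\prod L^T(s,\tau_{L_i}\times\rho_i)^{n_i}=1$, and likewise for the duals. So by the functional equations, the product over $T$ of the numerators of the $\fd_{v'}(L_i,\rho_i)^{n_i}$ is $1$. The same holds for the denominators, by the inductivity of local factors and the product formula for Langlands's $\lambda$-constants. This proves (4.2).

Now let $\eta$ be a character of $L$ of finite order, unramified above $v$, and let $\rho=\Ind_L^F\eta$. Since $\rho$ is unramified at $v$, there is a sum $\rho_0$ of characters of $F$ with the same component at $v$. By Brauer, $1=\sum n_i\Ind_{L_i}^F\phi_i$, with $\Gal(E/L_i)$ nilpotent and $\phi_i$ a character. Thus
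$$\rho-\rho_0=\sum_in_i\,\Ind_{L_i}^F\big(\phi_i\otimes(\rho-\rho_0)|_{L_i}\big).$$
By Mackey's formula, $\rho|_{L_i}$ is a sum of representations induced from characters of subfields of $E$, and these are subnormal over $L_i$. So (4.2) applies. The terms on the right contribute $1$, because $\rho$ and $\rho_0$ agree at $v$, and clearly $\fd_v(F,\rho_0)=1$. Hence $\fd_v(L,\eta)=1$.

The factor at $w$ in $\fd_v(L,\eta)$ is a rational function of $\eta(\varpi_w)q_w^{-s}$, and the $\eta(\varpi_w)$ are arbitrary roots of unity. So the identity holds for all unramified local characters. The lemma follows by additivity. \qed

\section{\bf An identity between Poincar\'e series}

In this section and the next, $F$ is totally real of degree $d$. Let $D$ be an even integer, divisible by the discriminant of $F$, such that $\fo=\cO_F[1/D]$ is principal. Let $S$ be the set of places dividing $D\infty$, and put $\hat\fo=\prod_{v\notin S}\cO_v$. We use the standard character $\psi$ of $\A_F/F$. It is unramified outside $S$, and $\fo^n$ is a self-dual lattice in $F_S^n$.

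Let $G=\Sp(2n)$ act on row vectors, preserving the antidiagonal form. Let $U$ be its upper triangular unipotent subgroup, with the generic character $\theta(u)=\psi(u_{12}+\dots+u_{n,n+1})$. The Siegel parabolic subgroup $P$, with Levi factor $\GL(n)$, is the stabilizer of the Lagrangian $\Lambda_0$ spanned by the last $n$ basis vectors. We put $U_n=U\cap\GL(n)$. In an Iwasawa decomposition $g=utk$ we view $t={\rm diag}(t_1,\dots,t_n)$ in $\GL(n)$, and set $\|t\|=\max_i|t_i|^{\pm1}$.

Fix a $\theta^{-1}$-generic representation $\tau^0_S$ of $G(F_S)$, supercuspidal at the finite places and in the discrete series at the infinite ones. Assume that its $K$-finite Whittaker functions satisfy
$$|W(utk)|\ll\prod_{v\in S}\|t_v\|^{-A}.\leqno(5.1)$$
For any given $A$, this holds when the Harish-Chandra parameters are far enough from the walls ([TV]; [Wal], section 15.2). Let $\mathcal T$ be the set of globally $\theta^{-1}$-generic cuspidal representations $\tau$ of $G(\A_F)$ with $\tau_S\simeq\tau_S^0$. We assume that they are tempered at every place.

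Let $\mathcal P$ be the set of primes $p\nmid D$ which split completely in some fixed Galois extension of $\Q$ containing $F$, $\zeta_3$, and the cube roots of the primes dividing $D$. For $p\in\mathcal P$, let $\chi=\chi_p$ be a cubic Dirichlet character modulo $p$, composed with the norm from $F$. It is trivial at every place in $S$.

For each $v\notin S$, let $\Pi_v$ be an unramified representation of $\GL(n,F_v)$ whose Satake parameters satisfy $q_v^{-1/2}<|\alpha|<q_v^{1/2}$. Suppose we are given a monomial $\epsilon_S(s)=ab^s$, and functions $L_\infty(s)$, $L^\vee_\infty(s)$ which are non-zero, and are holomorphic and bounded in vertical strips in $\Re(s)\ge2$. We call $\Pi$ {\it nice} if the following holds for all $\tau\in\mathcal T$, all $p\in\mathcal P$, and all large finite $T\supset S$. The functions
$$\mathcal L(s)=L_\infty(s)L^T(s,\tau\times\Pi\chi),\qquad\mathcal L^\vee(s)=L^\vee_\infty(s)L^T(s,\tau\times\Pi^\vee\chi^{-1})$$
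extend to entire functions, bounded in vertical strips, and
$$\mathcal L(s)=\epsilon_S(s)\prod_{v\in T-S}\gamma(s,\tau_v\times\Pi_v\chi_v,\psi_v)\cdot\mathcal L^\vee(1-s).$$

\begin{stmt}{Theorem 5.2}
Suppose that $A$ is large enough in terms of $n$ and $d$. If $\Pi$ is nice, there is an isobaric representation $\pi$ of $\GL(n,\A_F)$ with $t(\pi_v)=t(\Pi_v)$ for all $v\notin S$.
\end{stmt}

From now on, $C$ denotes positive constants which depend only on $n$ and $d$. {\it They do not depend on $A$.} Implied constants may depend on all the fixed data, but not on $p$, $K$, $\Phi$, $x$ or $y$ below.

\step{The local integrals.}
Let $v\notin S$. Let $\omega$ be the Weil representation of the metaplectic cover of $G(F_v)$ on functions $\Phi$ on $F_v^n$, and let $e_n=(0,\dots,0,1)$. Let $I(s,\Pi_v\chi_v)$ be the genuine representation induced from $\gamma_\psi^{-1}\Pi_v\chi_v|\det|^{s-1/2}$ on $P$. Its sections $f_s$ are made scalar valued by the Whittaker functional. Then $(\omega(g)\Phi)(e_n)f_s(g)$ is a function on $G(F_v)$, which transforms on the left by $\theta$. For a Whittaker function $W$ of $\tau_v$, put
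$$Z(W,\Phi,f_s)=\int_{U\backslash G}W(g)\,(\omega(g)\Phi)(e_n)\,f_s(g)\,dg.$$
We need two results ([GPS], [GRS], [Ka]; the formulas for $\omega$ and $Z$ are collected in [Zh], section 3).

First, for normalized unramified data,
$$Z=L(s,\tau_v\times\Pi_v\chi_v)/L(2s,\Pi_v\chi_v,\sym^2).$$

Secondly, let $M$ be the standard intertwining operator to $I(1-s,\Pi_v^\vee\chi_v^{-1})$. Then
$$\gamma(2s-1,\Pi_v\chi_v,\sym^2,\psi)\,Z(W,\Phi,Mf_s)=c_v\,e(\tau_v)\,\gamma(s,\tau_v\times\Pi_v\chi_v,\psi)\,Z(W,\Phi,f_s).\leqno(5.3)$$
Here $e(\tau_v)$ is a fixed power of the central character of $\tau_v$ at $-1$, the factor on the right is Shahidi's, and $c_v$ is a constant of modulus $1$ independent of $\tau_v$. (Recall that $v$ is odd and $\psi_v$ is unramified.)

Let $\vartheta<1/2$ bound the exponents of $\Pi_v$. As $\tau_v$ is tempered, the Iwasawa decomposition and the usual estimates for Whittaker functions show that $Z$ converges for $\Re(s)>\vartheta$, for any holomorphic section. It is periodic in $\Im(s)$.

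For $v\nmid p$ let $f_{v,s}$ and $f'_{v,s}$ be the normalized spherical sections for $\Pi_v\chi_v$ and its dual. For $\fp|p$ let $J\subset G(\cO_\fp)$ be the Siegel parahoric subgroup. It has the character $\tilde\chi$ given by $\chi_\fp\circ\det$ on the upper left block. Let $f_{\fp,s}$ be the $\tilde\chi$-eigensection supported on $PJ$ whose value at $1$ is the normalized spherical vector, twisted by $\chi_\fp$. Put $f'_{\fp,s}=Mf_{\fp,1-s}$.

\begin{stmt}{Lemma 5.4}
For $k\in G(\cO_\fp)$, the vector $f'_{\fp,s}(k)$ is zero unless $\Lambda_0k$ is transversal to $\Lambda_0$ modulo $\fp$. It is always a multiple of the twisted spherical vector, by a scalar of modulus at most $1$ which is independent of $s$.
\end{stmt}

{\it Proof}. The section $f'$ is again a $\tilde\chi$-eigenvector. The double cosets $P(\cO_\fp)\backslash G(\cO_\fp)/J$ are indexed by the dimension $i$ of $\Lambda_0k\cap\Lambda_0$ modulo $\fp$. Let $w_i$ be the minimal Weyl representative; it inverts $n-i$ coordinates of the torus. Remove the twist by $\chi_\fp^{-1}$ from $f'(w_i)$. We get a vector of $\Pi_\fp^\vee$ on which an Iwahori subgroup acts by a character, equal to $\chi_\fp^2$ on $i$ diagonal entries and trivial on the others. Since $\Pi_\fp$ is unramified and $\chi_\fp^2$ is ramified, this vector is zero unless $i=0$.

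At $w_0$, the intertwining integral is the integral of $f$ over the opposite unipotent radical. The integrand is constant on the principal congruence subgroup, and zero outside it. \qed

\step{The global functions.}
Let $f_s$ and $f'_s$ be the products of these sections over $v\notin S$. For $g\in G(\A_F)$ put $Y(g)=\prod_{v\notin S}|\det t_v|_v$, so that $f_s=Y^sf_0$ and $f'_s=Y^sf'_0$. Put
$$a(s)=e\cdot\epsilon_S(s)\prod_{\fp|p}c_\fp^{-1}\,\gamma(2s-1,\Pi_\fp\chi_\fp,\sym^2,\psi),$$
where $e=\prod_{v\notin S}e(\tau_v)$. By the product formula, $e$ is determined by $\tau^0_S$. The $\gamma$-factors here are products of Gauss sums and monomials. So $a(s)$ is entire, and is $\ll p^{C(1+|\Re s|)}$ on vertical lines.

Let $B_p(s)$ be the Dirichlet series $L^S(2s,\Pi\chi,\sym^2)^{-1}=\sum b(\mathfrak a)N\mathfrak a^{-2s}$, truncated at $N\mathfrak a\le p$. Fix $X>0$, and put $H(s)=e^{s^2}X^sB_p(s)$. With integrals taken over a line $\Re(s)=\sigma\ge2$, define
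\begin{align*}
h(Y)&=\frac1{2\pi i}\int e^{s^2}X^sL_\infty(s)\,Y^s\,ds,\\
h_p(Y)&=\frac1{2\pi i}\int H(s)L_\infty(s)L^S(2s,\Pi\chi,\sym^2)\,Y^s\,ds,\\
h'_p(Y)&=\frac1{2\pi i}\int H(1-s)a(1-s)L^\vee_\infty(s)L^S(2s,\Pi^\vee\chi^{-1},\sym^2)\,Y^s\,ds.
\end{align*}
There is a constant $C_1=C_1(n,d)$ such that, for each fixed $\sigma\ge3$,
$$h(Y),\,h_p(Y)\ll Y^\sigma,\qquad h_p(Y)-h(Y)\ll(Y/p)^\sigma,\qquad h'_p(Y)\ll(p^{C_1}Y)^\sigma.\leqno(5.5)$$

From now on, $W$ is the complex conjugate of a $G(F_S)$-translate of a $K$-finite Whittaker function of $\tau_S^0$. For a Schwartz function $\Phi$ on $(\A_F^S)^n$, set
\begin{align*}
\Psi(g)&=W(g_S)\,h_p(Y(g))\,(\omega(g^S)\Phi)(e_n)\,f_0(g^S),\\
\Psi'(g)&=W(g_S)\,h'_p(Y(g))\,(\omega(g^S)\Phi)(e_n)\,f'_0(g^S).
\end{align*}
Both are left invariant under $U(F)$.

Let $K$ be a positive integer prime to $D$. We say that $\Phi$ has {\it level} $K$ if it is supported on $K^{-1}\hat\fo^n$, invariant under $K\hat\fo^n$, and bounded by $1$. We call $\gamma\in G(F)$ {\it $K$-admissible} if its torus parts satisfy $|t_{v,i}|_v\le|K|_v^{-1}$ for all $i$ and all $v\notin S$. Put
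$$R(\gamma)=\prod_{v\in S}\|t_v\|,\qquad Z=R\max(1,Y^{-1}),\qquad Z'=R\max(1,(p^{C_1}Y)^{-1}).$$

\begin{stmt}{Lemma 5.6}
Let $\Phi$ have level $K\ge p$. Then $\Psi$ and $\Psi'$ vanish at any $\gamma$ which is not $K$-admissible. For $T\ge1$, the number of $K$-admissible cosets in $U(F)\backslash G(F)$ with $Z'\le T$ is $\ll(KT)^C$, and
$$\sum_{Z(\gamma)\ge T}|\Psi(\gamma)|+\sum_{Z'(\gamma)\ge T}|\Psi'(\gamma)|\ll K^CT^{C-A}.$$
\end{stmt}

{\it Proof}. The span of the functions of level $K$ is stable under the unitary action of $G(\hat\fo)$. So $\omega(k)\Phi$ is supported on $K^{-1}\hat\fo^n$ and bounded by $K^C$. The spherical Whittaker function of $\Pi_v$ vanishes at $t$ unless $|t_1|\le\dots\le|t_n|$, and is at most $\|t\|^C$. With Lemma 5.4, this proves the first assertion.

For admissible $\gamma$ we have $Y\le K^C$ and $\prod_{v\notin S}\|t_v\|\le K^C/Y$. Using (5.1), and (5.5) with $\sigma=3$ or $\sigma=A$, we get
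$$\Psi(\gamma)\ll K^CZ^{C-A},\qquad\Psi'(\gamma)\ll K^CZ'^{\,C-A}.$$
The coset of $\gamma$ is determined by the exterior products of its last $i$ rows, for $i\le n$. These vectors have $v$-adic norm $|t_1\cdots t_i|_v^{-1}$, so their entries have height $\ll(KZ')^C$. Counting elements of $F$ of bounded height, and noting that $Z'\le Z$, we get the remaining assertions. \qed

\medskip

The same proof bounds the sums of $|\Psi(\gamma g)|$ and $|\Psi'(\gamma g)|$ for $g\in G(F_S)G(\hat\fo)$, with constants polynomial in $\|g\|$.

\begin{stmt}{Proposition 5.7}
If $\Pi$ is nice, then
$$\sum_{\gamma\in U(F)\backslash G(F)}\Psi(\gamma)=\sum_{\gamma\in U(F)\backslash G(F)}\Psi'(\gamma).$$
\end{stmt}

{\it Proof}. It suffices to take $W$ to be $K$-finite, and to prove the equality of the two Poincar\'e series as functions on $G(\A_F)$. They converge absolutely and have moderate growth, by Lemma 5.6. They depend equivariantly on $W$. Hence they are automorphic forms, isotypic at $S$ for the conjugate of $\tau^0_S$. They are cuspidal because this representation is supercuspidal at a finite place.

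So it is enough to compare their integrals against a factorizable cusp form $\phi$ in a representation $\tau$ with $\tau_S\simeq\tau_S^0$. Unfolding gives zero on both sides unless $\tau\in\mathcal T$. In that case we may take $\Phi$ factorizable, and the two integrals are a common factor $\int_{U\backslash G(F_S)}WW_{\phi,S}$ times
$$\frac1{2\pi i}\int_{(\sigma)}H(s)\mathcal Z(s)\,ds\quad{\rm and}\quad\frac1{2\pi i}\int_{(\sigma)}H(1-s)a(1-s)\mathcal Z'(s)\,ds.$$
Here $\sigma$ is large, and
$$\mathcal Z(s)=\mathcal L(s)\prod_{v\in T-S}L(2s,\Pi_v\chi_v,\sym^2)\,Z(W_{\phi,v},\Phi_v,f_{v,s}).$$
The function $\mathcal Z'$ is defined in the same way with the dual data. Both are holomorphic, and bounded in vertical strips, in a half-plane $\Re(s)\geq1/2-\epsilon$.

For $v\nmid p$, equation (5.3) says that the $v$-factor of $\mathcal Z'(1-s)$ is $e(\tau_v)\gamma(s,\tau_v\times\Pi_v\chi_v,\psi)$ times that of $\mathcal Z(s)$. No further constant appears, as one sees by testing with unramified data. For $\fp|p$ the symmetric square $L$-factor is $1$, and the other factors in (5.3) have been absorbed into $a(s)$. So the functional equation of $\mathcal L$ gives
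$$\mathcal Z(s)=a(s)\mathcal Z'(1-s).$$
Move both contours to $\Re(s)=1/2$ and replace $s$ by $1-s$ in the second. \qed

\section{\bf Proof of the converse theorem}

Let $W^S$ be the product of the normalized spherical Whittaker functions of the $\Pi_v$. Define a function on $\GL(n,\A_F)$ by
$${\bf W}(g)=W(g_S)\,h(|\det g_S|^{-1})\,|\det g_S|^{-(n+1)/2}\,W^S(g^S).$$
It transforms on the left under $U_n(\A_F)$ by the standard generic character. For $x\in F^n$ put
$$c(x,g)=\sum_{\substack{m\in U_n(F)\backslash\GL(n,F)\\ e_nm=x}}{\bf W}(mg),\qquad c(x)=c(x,1).$$
These sums converge absolutely, by the estimates of Lemma 5.6. Plainly
$$c(x,\gamma g)=c(x\gamma,g)\quad{\rm for}\ \gamma\in\GL(n,F).\leqno(6.1)$$

\begin{stmt}{Proposition 6.2}
The function $c(x)$ extends continuously from $F^n$ to $F_S^n$.
\end{stmt}

{\it Proof}. For $y\in F_S^n$ put $\la y\ra=\prod_{v\in S}\max(1,|y|_v)$, using the maximum norm. We have $\la y+y'\ra\le2^d\la y\ra\la y'\ra$. If $K$ and $J$ are prime to $D$, the product formula gives
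$$\la z\ra\ge(K/J)^d\quad{\rm for}\ 0\ne z\in(K/J)\fo^n.\leqno(6.3)$$
Fix $w\in C_c^\infty(F_S^n)$, and define
$$a_K(y)=K^{-nd}\sum_{x\in K^{-1}\fo^n}c(x)\,w(x)\,\psi_S(x\cdot y).$$
This function is periodic modulo $K\fo^n$. Put $\eta=1/10$ and $B=10nd$. Our aim in Steps 1 and 2 is to show that
$$a_K(y)\ll K^{-B}\quad{\rm if}\quad\la y-z\ra\ge K^\eta\ \ {\rm for\ all}\ z\in K\fo^n.\leqno(6.4)$$
We may assume that $K$ is large. Choose $p\in\mathcal P$ with $K^\delta\le p\le2K^\delta$. Here $\delta=\delta(n,d)$ is so small that each quantity $\ll p^C$ below is at most $K^{\eta/2}$. After this we take $A$ so large that each error term $K^Cp^{(C-A)/2n}$ is $\ll K^{-B}$.

\step{Step 1: A formula for $c(x)$.}
Let $K'\le K^2$ be a multiple of $K$ prime to $D$, and let $x\in K^{-1}\fo^n$ lie in the support of $w$. Apply Proposition 5.7 with $\Phi$ the characteristic function of $x+K'\hat\fo^n$. By Lemma 5.6, we may discard the terms with $Z\ge p^{1/2n}$ on the left, and those with $Z'\ge p^{1/2n}$ on the right.

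The Lagrangian $\Lambda_0\gamma$ has projective height
$${\rm Ht}(\gamma)\asymp\prod_v|\det t_v|_v^{-1}\le R^n/Y\le Z^n.$$
If $\Psi(\gamma)\ne0$, then $\Lambda_0\gamma\equiv\Lambda_0$ modulo every $\fp|p$. So either $\Lambda_0\gamma=\Lambda_0$ or ${\rm Ht}(\gamma)\gg p^d$. Hence the only terms left on the left side have $\gamma=m\in U_n(F)\backslash\GL(n,F)$.

For these, the Weil indices cancel, and $\chi^S(\det m)=1$ because $\chi$ is trivial at $S$. So $\Psi(m)$ is ${\bf W}(m)\Phi(e_nm)$, with $h_p$ in place of $h$. If $e_nm$ lies in $x+K'\fo^n$ and differs from $x$, then $R\gg\la e_nm\ra\gg K$ by (6.3), and the term has already been discarded. Finally $R^{-n}\le Y\le R^n$ for such $m$. So (5.5), with $\sigma=A/2n$, allows us to replace $h_p$ by $h$. We have shown that
$$c(x)=\sum_{\gamma\in\mathcal G}\Psi'(\gamma)+O(K^{-B}).\leqno(6.5)$$
Here $\mathcal G$ is the set of $K'$-admissible cosets with $Z'<p^{1/2n}$ for which $\Lambda_0\gamma$ is transversal to $\Lambda_0$; the transversality comes from Lemma 5.4. The set $\mathcal G$ is independent of $x$ and has $\ll K^C$ elements. Each of them has $R\le p$ and ${\rm Ht}(\gamma)\ll p^C$.

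Write $\gamma\in\mathcal G$ as $u\,m\,w_0\,u'$, with $u,u'$ in the unipotent radical of $P$, $m\in\GL(n,F)$, and $w_0$ the Weyl element of the big cell. The formulas for the Weil representation give
$$(\omega(\gamma)\Phi)(e_n)=\kappa_\gamma\int\psi^S(Q_\gamma(z))\,\Phi(z)\,dz,\qquad Q_\gamma(z)=z\,\mathsf B\,{}^tz+2z\cdot b,$$
with $\kappa_\gamma$ independent of $\Phi$. Up to signs and the order of coordinates, $b=e_nm$, and $\Lambda_0\gamma$ is the graph of the rational symmetric matrix $\mathsf B$.

The entries of $\mathsf B$ are ratios of Pl\"ucker coordinates. So $\la\mathsf B\ra\ll p^C$, and $J\mathsf B$ has entries in $\fo$ for some integer $J\ll p^C$ prime to $D$. The Iwasawa decomposition of $w_0u'$ gives $|b|_v\ll\|t_v\|\max(1,|\mathsf B|_v)^C$ for $v\in S$, so that $\la b\ra\ll p^C$ also.

Since $Q_\gamma(x)\in F$, the integral equals
$$\psi_S(-Q_\gamma(x))\int_{K'\hat\fo^n}\psi^S\big(Q_\gamma(z)+2x\,\mathsf B\,{}^tz\big)\,dz.$$
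The last integral depends only on $x\mathsf B$ modulo $K'^{-1}\fo^n$. Put $J'=J/\gcd(J,K'/K)$. As a function of $x$, then,
$$\Psi'(\gamma)=\psi_S(-Q_\gamma(x))\,G_\gamma(x),\leqno(6.6)$$
where $G_\gamma\ll K^C$, and $G_\gamma$ is periodic modulo $J'K^{-1}\fo^n$.

\step{Step 2: Poisson summation.}
Let $y$ be as in (6.4). We can choose $K'$ so that, for every $\gamma\in\mathcal G$,
$$\la y-z\ra\ge K^\eta\quad{\rm for\ all}\ z\in(K/J')\fo^n.\leqno(6.7)$$
Indeed, $K'=K$ will do unless $\la y-z_0\ra<K^\eta$ for some $z_0$ whose order $J_0$ modulo $K\fo^n$ is prime to $D$ and at most $K^\eta$. In that case $J_0>1$, by the hypothesis on $y$. Let $q$ be a prime dividing $J_0$, and take $K'=Kq^j$ with $K^\eta\le q^j\le K^{2\eta}$. Then every $J'$ is prime to $q$. So any $z\in(K/J')\fo^n$ differs from $z_0$, and (6.3) gives $\la z-z_0\ra\ge K^{1-2\eta}$. This implies (6.7).

Insert (6.5) and (6.6) into $a_K(y)$. Break the sum over $x$ into cosets of $J'K^{-1}\fo^n$, and apply Poisson summation to each. We get $\ll K^C$ sums, with coefficients $\ll K^C$, of the values at $y-z$, for $z\in(K/J')\fo^n$, of the Fourier transform of $w(x)\psi_S(-Q_\gamma(x))$. Integrating by parts at infinity, and using local constancy at the finite places of $S$, we see that such a value is
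$$\ll_k(p^C/\la y-z\ra)^k\le\la y-z\ra^{-k/2}$$
for every $k$. The number of $z$ with $\la y-z\ra\le T$ is $\ll(KT)^C$. Taking $k$ large and using (6.7), we obtain (6.4).

\step{Step 3: Passage to the limit.}
Choose integers $K_1|K_2|\cdots$, prime to $D$, with $K_j<K_{j+1}\le K_j^2$, such that every integer prime to $D$ divides one of them. By orthogonality of characters,
$$a_{K_j}(y)=\sum_{z\in K_j\fo^n/K_{j+1}\fo^n}a_{K_{j+1}}(y+z).$$
If $\la y\ra\le K_j^{1/2}$, then by (6.3) the estimate (6.4) applies to all the terms with $z\neq0$. So the $a_{K_j}$ converge to a continuous function $a$, and
$$a_{K_j}(y)-a(y)\ll K_j^{nd-B}\quad{\rm for}\ \la y\ra\le K_j^{1/2}.\leqno(6.8)$$
For large $\la y\ra$, choose $j$ with $K_j^\eta\le\la y\ra\le K_j^{2\eta}$. Then (6.4) and (6.8) give $a(y)\ll\la y\ra^{nd-B}$. The set $\la y\ra\le T$ has volume $\ll T^{n+1}$, so $a$ is integrable.

For $x\in K_j^{-1}\fo^n$, Fourier inversion gives
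$$c(x)w(x)=\int_{F_S^n/K_j\fo^n}a_{K_j}(y)\,\psi_S(-x\cdot y)\,dy.$$
The set $\la y\ra\le K_j^{2\eta}$ embeds in this quotient. We use (6.8) on it and (6.4) outside it, and let $j\to\infty$. The result is
$$c(x)w(x)=\int_{F_S^n}a(y)\,\psi_S(-x\cdot y)\,dy\quad{\rm for\ all}\ x\in F^n.$$
The right side is continuous on $F_S^n$, and $w$ was arbitrary. \qed

\medskip

{\it Proof of Theorem 5.2}. Translating ${\bf W}$ on the right by $g\in\GL(n,F_S)$ amounts to translating $W$, changing $X$, and multiplying by a constant. As $\fo$ is principal,
$$\GL(n,\A_F)=\GL(n,F)\,\GL(n,F_S)\,\GL(n,\hat\fo).$$
So by (6.1) and Proposition 6.2, $c(x,g)$ extends continuously to $x\in F_S^n$ for every $g$. Define
$$\Theta(g)=|\det g_S|\int_{F_S^n}c(x,g)\,w(xg_S)\,dx.$$
By (6.1), $\Theta$ is left invariant under $\GL(n,F)$. It is right invariant under $\GL(n,\hat\fo)$. It is an eigenfunction of the Hecke operators at each $v\notin S$, with the eigenvalues of $\Pi_v$, because this is true of $c(x,\cdot)$ for rational $x$.

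For $g\in\GL(n,F_S)$, the integral is the number $a(0)$ attached to the translated data. The implied constants in the proof of Proposition 6.2, and the lower bounds imposed there on $K$, depend polynomially on the constant in (5.1), on $X^{\pm1}$, and on the support and the smoothness of $w$. So they are polynomial in $\|g\|$. By (6.8) and the trivial bound $a_K(0)\ll K^C$, the function $\Theta$ is continuous and of moderate growth.

We can make $\Theta$ non-zero. Indeed, $c(e_n,g)$ is the usual sum of ${\bf W}$ over the mirabolic subgroup, so its Whittaker coefficient at $1$ is ${\bf W}(1)=W(1)h(1)$. Choose $W$ and $X$ so that this is non-zero. Then $c(\cdot,g)\ne0$ for some $g$, and $\Theta(g)\ne0$ for a suitable $w$.

A non-zero function of moderate growth has a non-zero cuspidal component along some parabolic subgroup ([MW], I.3.4). So there are a Levi subgroup $\prod_{i=1}^k\GL(n_i)$, cuspidal representations $\pi_1,\dots,\pi_k$ unramified outside $S$, and a cusp form in $\otimes\pi_i$, whose pairing with the constant term of a translate of $\Theta$ is a non-zero continuous function $\beta$ on the split central torus $\R^k$.

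By the Satake isomorphism, the Hecke equations at $v$ become difference equations for $\beta$, in the translations by $\log q_v$ along the $k$ axes. The ring generated by these translations and their inverses is finite over the image of the Hecke algebra. Take two places of different residue characteristics. The translates of $\beta$ by the dense subgroup which they define then span a finite dimensional space. This space is stable under all translations, so it contains an exponential function. That exponential satisfies the Hecke equations at every $v\notin S$. This says exactly that $t(\Pi_v)$ is the Satake parameter of $\boxplus_i\,\pi_i|\det|^{s_i}$, for complex numbers $s_i$ independent of $v$. \qed

\section{\bf Proof of Theorem C}

Let $E$ be the Galois closure of $L/F$, of degree $m$. Choose a prime $N=2n+1>m$ with $k=n-r[L:F]\ge0$. Choose $D$ as in section 5, divisible by all the primes over which $L/\Q$ or $\sigma$ ramifies. Since the class group is generated by primes outside any given finite set, we can make $D$ prime to any given odd prime over which they are unramified.

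\step{The twisting representations.}
Let $v$ be a finite place. Every multiplicity-free sum of irreducible orthogonal representations of $W_{F_v}$, of dimension $N$ and trivial determinant, is the parameter of a generic supercuspidal representation of $\Sp(2n,F_v)$ ([JSo]; see also [Li1]). After conjugating by a similitude, we may assume it to be $\theta^{-1}$-generic. Such sums always exist: take $n$ dihedral representations and a character.

At a place $u|2$ we can take the parameter to be {\it irreducible}. The unramified extension of $F_u$ of degree $N$ has more square classes than $F_u$, so it has a quadratic character which is not Galois invariant. Induce this character, and twist the result by its determinant.

These choices, together with generic discrete series satisfying (5.1), define $\tau^0_S$. Each $\tau\in\mathcal T$ has a functorial transfer to $\GL(N,\A_F)$, which preserves the twisted $\gamma$-factors at every place, and whose local components depend only on those of $\tau$ ([CKPS]). We denote the transfer by $\tau$ also. It is supercuspidal at $u$, hence cuspidal. It is self-dual and regular algebraic, with trivial central character. It is tempered at all finite places by [Ca], and so the original representation is tempered. Thus Theorem D applies to it.

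\step{Verification of the hypothesis.}
Let $w$ lie above a finite place in $S$. The parameter $\tau_{L,w}$ has trivial determinant, and its restriction to the Weil group of the completion of $E$ is fixed. So there are finitely many possibilities for it as $\tau$ varies. Let $\mu$ be a Dirichlet character whose conductor is a high power of $D$, composed with the norm. By (1.2), the $\gamma$-factors of $\tau_L\times\sigma\mu$ and $\tau\otimes\mu$ at the finite places above $S$ are then monomials independent of $\tau$. For $v\notin S$ put
$$\Pi_v=\Big(\bigoplus_{w|v}\Ind_{L_w}^{F_v}(\sigma_w)\oplus1^{\oplus k}\Big)\otimes\mu_v.$$
The bounds required of $t(\Pi_v)$ follow from those for $\sigma$ ([JS]). Choose $\mathcal P$ so that its members split completely in $E$. By Theorem D,
$$L^T(s,\tau\times\Pi\chi)=L^T(s,\tau_L\times\sigma\mu\chi)\,L^T(s,\tau\otimes\mu\chi)^k.$$
Since $N>r$, the right side, completed at infinity, is entire and bounded in vertical strips, and has a functional equation. Its factors at $S$ do not depend on $\tau$ or $\chi$. At $v\notin S$, its $\gamma$-factor is $\gamma(s,\tau_v\times\Pi_v\chi_v,\psi_v)$. For $v|p$ this is clear, and for $v\nmid p$ it follows from Lemma 4.1 and inductivity for unramified extensions. So $\Pi$ is nice.

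\step{Conclusion.}
By Theorem 5.2, after untwisting by $\mu$, there is an isobaric $\pi=\boxplus_i\,\pi_i|\det|^{s_i}$, with $\pi_i$ cuspidal and $s_i$ real, whose parameter at $v\notin S$ is $\oplus_w\Ind(\sigma_w)\oplus1^{\oplus k}$.

The series $\log L^S(s,\pi\times\overline\pi)$ converges for $\Re(s)>1$, by the Cauchy--Schwarz inequality and the corresponding fact for $\sigma$. If the smallest $s_i$ were negative, (1.1) would give this $L$-function a pole at $1-2s_i>1$. So all the $s_i$ are non-negative. Since the central character is unitary, they are all zero.

Finally, $L^S(s,\pi)=L^S(s,\sigma)\zeta_F^S(s)^k$ has a pole of order at least $k$ at $s=1$. So $\pi$ contains the trivial character at least $k$ times. Removing $k$ copies gives $I_L^F(\sigma)$. By (1.1) it does not depend on $D$, and the last assertion of Theorem C follows on varying $D$. \qed

\medskip

By section 2, Theorem A is now proved.

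\section{\bf New cases, and the strong Dedekind conjecture}

Tensor products of solvable representations are solvable. So is $\Ind_N^F(1)\ominus1$ for a solvable extension $N/F$, and its $L$-function is $\zeta_N(s)/\zeta_F(s)$. Corollary B therefore follows from Theorem A.

Over the fields of Theorem A, this strengthens the applications in [Ra]. The $16$-dimensional primitive representations of its section 8, shown there to have entire $L$-functions, are modular. So are the odd dimensional orthogonal representations of its Proposition C. Its Theorem 9.3, on certain extensions of degree $3^a$, now holds for every solvable extension. In dimension $4$, Theorem A includes in particular the primitive symplectic representations with projective image $(\Z/2)^4\rtimes H$, where $H$ is the dihedral group of order $10$ or the Frobenius group of order $20$.

\section*{\bf Bibliography}

\begin{description}
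\item[{[ACC]}] P. Allen et al., Potential automorphy over CM fields, Ann. of Math. {\bf 197} (2023).
\item[{[AC]}] J. Arthur and L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. Math. Studies {\bf 120} (1989).
\item[{[BFL]}] A. Booker, M. Farmer and M. Lee, An extension of Venkatesh's converse theorem to the Selberg class, Forum Math. Sigma {\bf 11} (2023).
\item[{[CG]}] F. Calegari and D. Geraghty, Modularity lifting beyond the Taylor--Wiles method, Invent. Math. {\bf 211} (2018).
\item[{[Ca]}] A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. {\bf 161} (2012).
\item[{[Cl]}] L. Clozel, Motifs et formes automorphes, in {\it Automorphic forms, Shimura varieties, and $L$-functions} I, Academic Press (1990).
\item[{[CHT]}] L. Clozel, M. Harris and R. Taylor, Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, Publ. Math. IH\'ES {\bf 108} (2008).
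\item[{[CKPS]}] J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, Functoriality for the classical groups, Publ. Math. IH\'ES {\bf 99} (2004).
\item[{[CPS]}] J. Cogdell and I. Piatetski-Shapiro, Converse theorems for $\GL_n$, Publ. Math. IH\'ES {\bf 79} (1994).
\item[{[De]}] P. Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in Lecture Notes in Math. {\bf 349} (1973).
\item[{[Fr]}] J. Franke, Harmonic analysis in weighted $L_2$-spaces, Ann. Sci. \'Ecole Norm. Sup. {\bf 31} (1998).
\item[{[Ga]}] W. T. Gan, Triality and adjoint lifting for $\GL(3)$, arXiv:2512.08307.
\item[{[GPS]}] S. Gelbart and I. Piatetski-Shapiro, $L$-functions for $G\times\GL(n)$, in Lecture Notes in Math. {\bf 1254} (1987).
\item[{[GS]}] S. Gelbart and F. Shahidi, Boundedness of automorphic $L$-functions in vertical strips, J. Amer. Math. Soc. {\bf 14} (2001).
\item[{[GRS]}] D. Ginzburg, S. Rallis and D. Soudry, $L$-functions for symplectic groups, Bull. Soc. Math. France {\bf 126} (1998).
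\item[{[Ha]}] M. Harris, Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications, in Progr. Math. {\bf 270} (2009).
\item[{[HT]}] M. Harris and R. Taylor, {\it The geometry and cohomology of some simple Shimura varieties}, Ann. Math. Studies {\bf 151} (2001).
\item[{[He]}] G. Henniart, Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique, Invent. Math. {\bf 139} (2000).
\item[{[JPSS1]}] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Automorphic forms on $\GL(3)$ II, Ann. of Math. {\bf 109} (1979).
\item[{[JPSS2]}] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Rankin--Selberg convolutions, Amer. J. Math. {\bf 105} (1983).
\item[{[JS]}] H. Jacquet and J. Shalika, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. {\bf 103} (1981).
\item[{[JSo]}] D. Jiang and D. Soudry, On the local descent from $\GL(n)$ to classical groups, Amer. J. Math. {\bf 134} (2012).
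\item[{[Ka]}] E. Kaplan, Complementary results on the Rankin--Selberg gamma factors of classical groups, J. Number Theory {\bf 146} (2015).
\item[{[KT]}] C. Khare and J. Thorne, Potential automorphy and the Leopoldt conjecture, Amer. J. Math. {\bf 139} (2017).
\item[{[Lab]}] J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in {\it On the stabilization of the trace formula}, International Press (2011).
\item[{[La]}] R. P. Langlands, {\it Base change for $\GL(2)$}, Ann. Math. Studies {\bf 96} (1980).
\item[{[Li1]}] B. Liu, Genericity of representations of $p$-adic $\Sp_{2n}$ and local Langlands parameters, Canad. J. Math. {\bf 63} (2011).
\item[{[Li2]}] B. Liu, Two alternative proofs of Artin holomorphy and the extended Riemann hypothesis, with applications, arXiv:2612.28560.
\item[{[Ma1]}] K. Martin, A symplectic case of Artin's conjecture, Math. Res. Lett. {\bf 10} (2003).
\item[{[Ma2]}] K. Martin, Modularity of hypertetrahedral representations, C. R. Math. Acad. Sci. Paris {\bf 339} (2004).
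\item[{[MW]}] C. Moeglin and J.-L. Waldspurger, {\it Spectral decomposition and Eisenstein series}, Cambridge (1995).
\item[{[NT]}] J. Newton and J. Thorne, Symmetric power functoriality for holomorphic modular forms II, Publ. Math. IH\'ES {\bf 134} (2021).
\item[{[Raj]}] C. S. Rajan, On the image and fibres of solvable base change, Math. Res. Lett. {\bf 9} (2002).
\item[{[Ra]}] D. Ramakrishnan, Modularity of solvable Artin representations of GO$(4)$-type, Int. Math. Res. Not. (2002), no. 1. Sections and statements are numbered as in the arXiv version of 2001.
\item[{[Sh]}] F. Shahidi, On certain $L$-functions, Amer. J. Math. {\bf 103} (1981).
\item[{[Th1]}] J. Thorne, On the automorphy of $l$-adic Galois representations with small residual image, with an appendix by R. Guralnick, F. Herzig, R. Taylor and J. Thorne, J. Inst. Math. Jussieu {\bf 11} (2012).
\item[{[Th2]}] J. Thorne, A $2$-adic automorphy lifting theorem for unitary groups over CM fields, Math. Z. {\bf 285} (2017).
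\item[{[TV]}] P. Trombi and V. S. Varadarajan, Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum, Acta Math. {\bf 129} (1972).
\item[{[Tu]}] J. Tunnell, Artin's conjecture for representations of octahedral type, Bull. Amer. Math. Soc. {\bf 5} (1981).
\item[{[Ve]}] A. Venkatesh, {\it Limiting forms of the trace formula}, thesis, Princeton University (2002).
\item[{[Wal]}] N. Wallach, {\it Real reductive groups} II, Academic Press (1992).
\item[{[Wan]}] J. Wang, Strong Artin conjecture for generalized octahedral representations in $\GL_3$, arXiv:2609.38231.
\item[{[Zh]}] Q. Zhang, A local converse theorem for $\Sp_{2r}$, arXiv:1705.01692.
\end{description}

\end{document}
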